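# Deligne–Lusztig varieties and Broué's conjecture for principal blocks in characteristic at least 13

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cohomology complexes of Deligne–Lusztig varieties induce the splendid derived equivalences predicted by Broué and Rickard. The result covers the unipotent blocks with abelian defect of finite reductive groups, under the usual restrictions on the prime ℓ. It also covers all blocks, in non-defining characteristic ℓ ≥ 5, of simple groups of Lie type with abelian Sylow ℓ-subgroups. Using the classification of finite simple groups, we deduce Broué's abelian defect group conjecture for the principal ℓ-block of every finite group when ℓ ≥ 13.

## 1. Introduction

Let $\ell$ be a prime and $k$ a sufficiently large finite field of characteristic $\ell$. Let $b$ be a block of a finite group $\Gamma$ with abelian defect group $D$. Broué [Br] conjectured that $b$ is derived equivalent to its Brauer correspondent in $N_\Gamma(D)$. Rickard [Ri96] conjectured that the equivalence can be realised by a splendid Rickard complex. We call this stronger statement the *splendid conjecture*.

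Splendid equivalences lift from $k$ to a complete discrete valuation ring [Ri96, Theorem 5.2], so we work over $k$. If $(D,e)$ is a maximal $b$-Brauer pair, the Brauer correspondent may be replaced by the splendidly Morita equivalent algebra $kN_\Gamma(D,e)e$.

### Previous results

Broué's conjecture is known for cyclic defect groups (Rickard, Linckelmann, Rouquier; see [Ro98]), for symmetric and general linear groups [ChR], for alternating groups [Ma04], and for the principal block of $\mathrm{SL}_2(\ell^n)$ [Ok]. For principal blocks of arbitrary finite groups it is known when $\ell=2$ [CrR] and when $|D|=9$ [KK]. Many individual blocks have been treated. An example is the 3-block of defect 2 of $\mathsf{Co}_1$ in [KMN], part of a programme to settle the conjecture through quasi-simple groups.

The central case is that of groups of Lie type in non-defining characteristic. Here Broué predicted that the equivalence comes from a Deligne–Lusztig variety [Br, BM, DM]. This geometric form was known mainly for $\ell\mid q-1$ [Pu] and for curves and Coxeter varieties [Ro02, BR06, DR]. Categorical actions give equivalences at linear primes for classical groups; see [DVV].

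Recently Eteve [Et] proved that the derived endomorphism algebra of the cohomology complex is concentrated in degree zero, for suitable roots of the full twist and suitable non-extendable periodic elements. The application to Broué's conjecture is left there to future work.

### New results

Let $G$ be a connected reductive group over $\overline{\mathbb F}_p$, with $p\ne\ell$. Let $F$ be an endomorphism of $G$, some power of which is a Frobenius map.

**Theorem A.** *Suppose $F$ is the Frobenius map of an $\mathbb F_q$-structure, and let $d$ be the order of $q$ modulo $\ell$. Let $b$ be a block of $kG^F$ with maximal Brauer pair $(D,e)$. Assume that*

$$L=C_G^\circ(D)\text{ is a $d$-split Levi subgroup},\qquad D\le Z^\circ(L),\qquad C_{G^F}(D)=L^F .$$

*Let $Y$ be any Deligne–Lusztig variety attached in §2 to $L$ and a root of unity of order $d$. Then, up to homotopy, the right action of $L^F$ on $R\Gamma_c(Y,k)e$ extends to $N_{G^F}(D,e)$. The resulting complex is a splendid Rickard complex between $kG^Fb$ and $kN_{G^F}(D,e)e$.*

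Theorem 6.1 is a more general version that includes automorphisms and the Suzuki and Ree groups.

**Theorem B.** *The splendid conjecture holds for the following blocks.*

1. *Every $\ell$-block of $G^F$, if $G$ is simple, $\ell\ge5$, and $G^F$ has abelian Sylow $\ell$-subgroups.*
2. *Every unipotent $\ell$-block of $G^F$ with abelian defect groups, if $F$ is a Frobenius map and $\ell$ is odd, good for $G$, prime to $|(Z(G)/Z^\circ(G))^F|\cdot|(Z(G^*)/Z^\circ(G^*))^F|$, and different from $3$ when there is a factor of type ${}^3D_4$.*

For example, (2) applies to $\mathrm{GU}_n(q)$, $\mathrm{Sp}_{2n}(q)$ and $\mathrm{SO}_n^{\pm}(q)$ for every odd $\ell\ne p$, including the unitary primes.

**Theorem C.** *If $\ell\ge13$, the splendid conjecture holds for the principal block of every finite group with abelian Sylow $\ell$-subgroups. The same is true for $\ell\in\{5,7,11\}$ if the group has no composition factor in the following list:*

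- *$\ell=5$: ${}^2F_4(2)'$, $J_2$, $He$, $Suz$, $Fi_{22}$, $Fi_{23}$, $Fi_{24}'$;*
- *$\ell=7$: $Co_1$, $Th$, $B$;*
- *$\ell=11$: $M$.*

Only Theorem C uses the classification of finite simple groups. We do not treat non-principal blocks of arbitrary finite groups.

### Method

The main step is a derived Mackey formula, Theorem 2.1. For a minimal $d$-split Levi subgroup and a single variety it overlaps with [Et], whose proof also filters by relative position and shows that most terms vanish. We need arbitrary $d$-split Levi subgroups and *pairs* of varieties, because these arise in centralisers of $\ell$-subgroups and under automorphisms. Our proof does not use [Et].

Choosing parabolic subgroups by means of eigenvectors goes back to Springer and to [BM, DM, HN]. The passage to splendid equivalences in §5 builds on the local methods of [Bo, Ro02, BDR] and on Clifford theory as in [Ma96].

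**Conventions.** Functors on sheaves are derived, and equivariant complexes are objects of the equivariant derived category. For a complex $V$ of $k\Gamma$-modules, $V^\vee$ is its dual, and $V_{h\Gamma}$ and $V^{h\Gamma}$ are its derived coinvariants and invariants. The last two agree when $V$ is perfect. The symbol $\simeq$ denotes homotopy equivalence.

## 2. The Mackey formula

There is a real number $q>1$ such that, for every $F$-stable torus $S$, the map $F$ acts on $X_*(S)\otimes\mathbb R$ as $q\varphi$ with $\varphi$ of finite order. Fix a root of unity $\zeta=e^{i\vartheta}$ with $0\le\vartheta\le\pi$.

A **$\zeta$-datum** of $G$ is a pair $(L,a)$, where $L$ is an $F$-stable Levi subgroup and $a\in X_*(Z^\circ L)\otimes\mathbb C$ satisfies

$$\varphi a=\zeta a,\qquad \operatorname{Re}\alpha(a)\neq0\ \text{ for all roots $\alpha$ of $G$ outside $L$.}$$

We call $L$ **$\zeta$-split** if such an $a$ exists. If $F$ is a Frobenius map and $\zeta$ has order $d$, this means that $L$ is $d$-split. Indeed, a root vanishing on the $\zeta$-eigenspace also vanishes on its Galois conjugates.

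For $t\in\mathbb R$, let $P(t)$ be the parabolic subgroup whose roots satisfy $\operatorname{Re}(e^{it\vartheta}\alpha(a))\ge0$. Let $U(t)$ be its unipotent radical. Then $F(P(t))=P(t+1)$. Call $t$ a **wall** of $a$ if equality holds for some root outside $L$. If $t$ is not a wall, $L$ is a Levi complement of $P(t)$. Put

$$Y_a=Y_a^G=\{gU(0)\in G/U(0): g^{-1}F(g)\in U(0)U(1)\}.$$

This variety is smooth. Its dimension $\nu$ is the number of roots of $U(0)$ that are not roots of $U(1)$. Since $\vartheta\le\pi$, each root changes sign at most once on $[0,1]$. If $m\vartheta=2\pi s$, each root outside $L$ passes from positive to negative $s$ times on $[0,m]$. Hence

$$\nu=\frac{\vartheta}{2\pi}(\dim G-\dim L).\tag{2.1}$$

The complex $R\Gamma_c(Y_a,k)$ is perfect over $kG^F$ and over $kL^F$. Group algebras are symmetric, so the functors

$$R_a=R\Gamma_c(Y_a,k)\otimes^{\mathbf L}_{kL^F}-,\qquad {}^*\!R_a=R\mathrm{Hom}_{kG^F}(R\Gamma_c(Y_a,k),-)$$

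are biadjoint. They preserve perfect complexes. If $(K,c)$ is a $\zeta$-datum of $L$, then $(K,a+\varepsilon c)$ is a $\zeta$-datum of $G$ for small $\varepsilon>0$. Transitivity of Deligne–Lusztig induction gives

$$R_{a+\varepsilon c}\cong R_aR_c.\tag{2.2}$$

Call a perfect complex $M$ of $kL^F$-modules **cuspidal** if ${}^*\!R_cM=0$ for every $\zeta$-datum $(K,c)$ of $L$ with $K\ne L$.

**Theorem 2.1.** *Let $(L,a)$ and $(L',a')$ be $\zeta$-data of $G$ with $\dim L=\dim L'$. Let $M$ and $M'$ be perfect complexes over $kL^F$ and $kL'^F$, with $M$ cuspidal. Then*

$$R\mathrm{Hom}_{kG^F}(R_{a'}M',R_aM)$$

*is an iterated extension of the complexes $R\mathrm{Hom}_{kL^F}({}^gM',M)$, one for each coset $L^Fg$ with $g\in G^F$ and ${}^gL'=L$.*

## 3. Proof of Theorem 2.1

We follow the relative position of two parabolic subgroups as $t$ runs from $0$ to $1$. On any stratum that contributes cohomology, a certain real function increases whenever the relative position changes. This function is $F$-invariant, so the position must be constant.

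### 3.1. Chains

A *chain* is a sequence $\mathbf P=(P_0,\dots,P_r)$ of parabolic subgroups $P_j=LU_j$ with a common $F$-stable Levi complement $L$ and with $P_r=F(P_0)$. For $(g_0,\dots,g_{r-1})\in G^r$ we always put $g_r=F(g_0)$. By Lang's theorem,

$$\Lambda:G^r\to G^r,\qquad (g_j)\mapsto(h_1,\dots,h_r),\quad h_j=g_{j-1}^{-1}g_j,$$

is a torsor for the diagonal left action of $G^F$. Right multiplication by $(y_j)\in G^r$ descends to the transitive *gauge action* $h_j\mapsto y_{j-1}^{-1}h_jy_j$.

Define

$$\mathcal P(\mathbf P)=\prod_{j<r}G/P_j,\quad X(\mathbf P)=\{(g_jP_j):h_j\in P_{j-1}P_j\},\quad Y(\mathbf P)=\{(g_jU_j):h_j\in U_{j-1}U_j\}.$$

Write $\iota$ for the inclusion $X(\mathbf P)\to\mathcal P(\mathbf P)$. The map $Y(\mathbf P)\to X(\mathbf P)$ is an $L^F$-torsor. Thus $M\in D^b(kL^F)$ defines a $G^F$-equivariant complex $\underline M$ on $X(\mathbf P)$. Likewise, the torsor $l\mapsto lF(l)^{-1}$ defines a complex $\mathcal L_M$ on $L$.

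Let $\rho_j:P_{j-1}P_j=U_{j-1}LU_j\to L$ be the projection, and let $m:L^r\to L$ be multiplication. We use three facts.

**(F1)** The pullback of $\underline M$ to $\Lambda^{-1}(\prod P_{j-1}P_j)$ is $\Lambda^*(\prod\rho_j)^*m^*\mathcal L_M$.

Indeed, a point $(g_jl_jU_j)$ with $l_j\in L$ lies in $Y(\mathbf P)$ exactly when $\rho_j(h_j)=l_{j-1}l_j^{-1}$ for all $j$. Such points correspond to the solutions of $l_0F(l_0)^{-1}=\rho_1(h_1)\cdots\rho_r(h_r)$.

**(F2)** If each root changes sign at most once along $\mathbf P$, the first projection identifies $Y(\mathbf P)$ with the usual Deligne–Lusztig variety of $P_0$.

For three consecutive terms we have $U_0\cap U_2\subset U_1=(U_1\cap U_0)(U_1\cap U_2)$. So the triples of cosets in the prescribed positions form the single orbit $G/(U_0\cap U_2)$. The middle term can therefore be omitted, and we iterate.

**(F3)** If a parabolic subgroup $R$ contains a maximal torus of $L$, then

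$$R\cap P_{j-1}P_j=(R\cap P_{j-1})(R\cap P_j).$$

Indeed, $P_{j-1}P_j=(U_{j-1}\cap U_j^-)P_j$, where $U_j^-$ is opposite to $U_j$. Moreover $R\cap U_j^-P_j=(R\cap U_j^-)(R\cap P_j)$ by [CGP, Proposition 2.1.8], and factorisations in $U_j^-P_j$ are unique.

**Lemma 3.1.** *Let $f:G^r\to Z=\prod_{j<r}G/H_j$ be the projection, where the $H_j$ are closed and connected. Let $\mathcal E$ be a bounded constructible $G^F$-equivariant complex on $Z$, and suppose $f^*\mathcal E\cong\Lambda^*\mathcal A$ equivariantly. Then $R\Gamma_c(Z,\mathcal E)_{hG^F}=0$ if and only if $R\Gamma_c(G^r,\mathcal A)=0$.*

*Proof.* We have $R\Gamma_c(G^r,\mathcal A)=R\Gamma_c(Z,\mathcal E\otimes f_!k)_{hG^F}$. The cohomology sheaves of $f_!k$ are $G^r$-equivariant, so they are constant with trivial action. Hence there is a spectral sequence

$$H^u\big(R\Gamma_c(Z,\mathcal E)_{hG^F}\big)\otimes H^v_c\big(\textstyle\prod H_j,k\big)\Longrightarrow H_c^{u+v}(G^r,\mathcal A).$$

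Both $u$ and $v$ are bounded above. If the left side is nonzero, its top corner survives. ∎

### 3.2. A monotone function

Let $\mathcal S$ be the set of double cosets $LnL'$ such that $L\cap{}^nL'$ contains a maximal torus. For any parabolic subgroups $P,P'$ with Levi complements $L,L'$, the Bruhat decomposition identifies $\mathcal S$ with $P\backslash G/P'$.

Choose $F$-stable maximal tori $T\subset L$ and $T'\subset L'$. Every $x\in\mathcal S$ contains an element $n$ with ${}^nT'=T$, unique up to $N_L(T)$ and $N_{L'}(T')$. Choose a Euclidean form on $X_*(T)\otimes\mathbb R$ invariant under the Weyl group and $\varphi$. Extend it to a Hermitian form, linear in the first variable, and put

$$\omega(x)=\omega(n)=\operatorname{Im}\langle a,n\cdot a'\rangle .$$

Since $\varphi a=\zeta a$ and $\varphi(n\cdot a')=\zeta\,F(n)\cdot a'$, we have

$$\omega(F(x))=\omega(x).\tag{3.1}$$

**Lemma 3.2.** *Let $[t_-,t_+]$ contain no wall of $a'$ and at most one wall of $a$, lying in its interior. Put $P_\pm=P(t_\pm)$, and let $P'$ be the parabolic subgroup of $a'$ on this interval. If $x,y\in\mathcal S$ and $P_-xP'\cap P_+yP'\ne\emptyset$, then $x=y$ or $\omega(x)<\omega(y)$.*

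*Proof.* We may assume there is a wall $\tau$. Choose $z$ in the intersection and a Borel subgroup $B_L\supset T$ of $L$. Join $B_LU(t_-)$ to $B_LU(t_+)$ by a minimal gallery of Borel subgroups containing $T$.

Let $B,\tilde B$ be consecutive terms, and let $\alpha$ be the root of $B$ that is not a root of $\tilde B$. It passes from positive to negative at $\tau$, so $e^{i\tau\vartheta}\alpha(a)=i\eta$ with $\eta>0$.

Suppose $z\in BnP'=(B\cap\tilde B)U_\alpha nP'$ with ${}^nT'=T$, and put $c=n\cdot a'$. If $U_\alpha\subset{}^nP'$, then $z\in\tilde BnP'$. Otherwise $\operatorname{Re}(e^{i\tau\vartheta}\alpha(c))<0$ and $U_{-\alpha}\subset{}^nP'$. Since $U_\alpha\subset\{1\}\cup U_{-\alpha}T\dot s_\alpha U_{-\alpha}$, we then have $z\in\tilde BnP'\cup\tilde B\dot s_\alpha nP'$.

Write $\langle a,\alpha^\vee\rangle=\kappa\,\alpha(a)$ with $\kappa>0$. In this second case

$$\omega(\dot s_\alpha n)-\omega(n)=-\kappa\operatorname{Im}\big(\alpha(a)\overline{\alpha(c)}\big)=-\kappa\eta\operatorname{Re}\big(e^{i\tau\vartheta}\alpha(c)\big)>0 .$$

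So at each step of the gallery, either $n$ can be kept or $\omega$ strictly increases. ∎

### 3.3. The filtration

Replacing $a'$ by $e^{i\varepsilon}a'$ for small $\varepsilon$ does not change $Y_{a'}$. We may therefore assume that $a$ and $a'$ have no common wall. Choose non-walls $0=t_0<\dots<t_r=1$ so that each interval $[t_{j-1},t_j]$ contains at most one wall of $a$ or $a'$.

This gives chains $\mathbf P$ and $\mathbf P'$ to which (F2) applies. Say that step $j$ has **type I** if its interval contains no wall of $a'$, so that $P'_{j-1}=P'_j$. Otherwise it has **type II**, and $P_{j-1}=P_j$.

The $G^r$-orbits $\mathcal O_{\mathbf x}$ on the projective variety $\mathcal P(\mathbf P)\times\mathcal P(\mathbf P')$ are indexed by $\mathbf x=(x_0,\dots,x_{r-1})\in\mathcal S^r$. Put $x_r=F(x_0)$. For $E\in D^b(kL'^F)$ define

$$\mathcal T_{\mathbf x}(E)=R\Gamma_c\big(\mathcal O_{\mathbf x},\ \iota_!\underline M\boxtimes\iota_*\underline E\big)_{hG^F}.$$

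This is a triangulated functor of $E$. By (2.1), both Deligne–Lusztig varieties have the same dimension $\nu$. Poincaré duality gives $(R_{a'}M')^\vee=R\Gamma(X(\mathbf P'),\underline{M'^\vee})[2\nu]$. By the Künneth formula,

$$R\mathrm{Hom}(R_{a'}M',R_aM)\ \text{ is an iterated extension of the }\ \mathcal T_{\mathbf x}(M'^\vee)[2\nu].\tag{3.2}$$

### 3.4. A vanishing criterion

Let $T'$ be an $F$-stable maximal torus of $L'$, let $B'\supset T'$ be a Borel subgroup of $L'$, and let $\theta:T'^F\to k^\times$ be a character. Let $E_\theta=R\Gamma(X^{L'}_{B'},\underline\theta)$ be the cohomology of the corresponding Deligne–Lusztig variety of $L'$.

By [BR03, Theorem A], the complexes $R\Gamma_c(Y^{L'}_{B'},k)$ generate the category of perfect complexes over $kL'^F$. So do their duals, which up to shift are iterated extensions of the $E_\theta$. Thus $\mathcal T_{\mathbf x}$ vanishes on perfect complexes if it vanishes on all $E_\theta$.

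Form the chain $\mathbf B'$ with $B'_j=B'U'_j$ for $j<r$ and $B'_r=F(B')U'_r$. By (F2) and transitivity,

$$Y(\mathbf B')\cong Y(\mathbf P')\times^{L'^F}Y^{L'}_{B'}.$$

So the proper map $\mathcal P(\mathbf B')\to\mathcal P(\mathbf P')$ pushes $\iota_*\underline\theta$ forward to $\iota_*\underline{E_\theta}$. By proper base change, $\mathcal T_{\mathbf x}(E_\theta)$ is an iterated extension of the complexes

$$R\Gamma_c\big(\tilde{\mathcal O},\ \iota_!\underline M\boxtimes\iota_*\underline\theta\big)_{hG^F},\tag{3.3}$$

where $\tilde{\mathcal O}$ runs over the orbits in $\mathcal P(\mathbf P)\times\mathcal P(\mathbf B')$ above $\mathcal O_{\mathbf x}$.

Fix such an orbit and any $F$-stable maximal torus $T\subset L$. The orbit contains a point $(P_j,n_jB'_j)_{j<r}$ with $n_j\in x_j$ and ${}^{n_j}T'=T$. Put $n_r=F(n_0)$. The stabilisers $H_j=P_j\cap{}^{n_j}B'_j$ are connected. Put

$$\Omega_j=n_{j-1}B'_{j-1}B'_jn_j^{-1}.$$

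Pull back $\mathcal L_\theta$ along $\Omega_j\cong B'_{j-1}B'_j\to T'$, and let $\mathcal K_j$ be the $*$-extension of this local system to $G$.

The local system $\mathcal L_\theta$ is multiplicative. So (F1), smooth base change and the Künneth formula show that $\iota_*\underline\theta$ pulls back to $\Lambda^*(\mathcal K_1\boxtimes\dots\boxtimes\mathcal K_r)$ along $(g_j)\mapsto(g_jn_jB'_j)$. Define

$$A_j=\rho_{j!}\big(\mathcal K_j|_{P_{j-1}P_j}\big),\qquad A=A_1\boxtimes\dots\boxtimes A_r .$$

By Lemma 3.1 and the projection formula, (3.3) vanishes if and only if

$$R\Gamma_c(L^r,\ m^*\mathcal L_M\otimes A)=0.\tag{3.4}$$

For a step of type II there is a second formula for $A_j$. Let $\lambda$ be a cocharacter of $Z^\circ(L)$ defining $P_j$, chosen divisible by the order of $\theta$. Then $\mathcal K_j$ is equivariant for conjugation by $\lambda$. The fixed, attracting and repelling loci of this action on $G$ are $L$, $P_j$ and the opposite parabolic subgroup $P_j^-$. Braden's hyperbolic localisation theorem ([Bra]; see [Ric] for torsion coefficients) gives

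$$A_j\cong\rho^-_*\,i^!\mathcal K_j,\qquad\text{where } i:P_j^-\hookrightarrow G,\quad\rho^-:P_j^-\to L.\tag{3.5}$$

### 3.5. Only constant sequences contribute

We claim that $A_j\ne0$ implies $x_{j-1}=x_j$ or $\omega(x_{j-1})<\omega(x_j)$.

In type I, $\mathcal K_j$ is supported on $n_{j-1}P'_jn_j^{-1}$. This set must therefore meet $P_{j-1}P_j$. So $P_{j-1}x_{j-1}P'_j\cap P_jx_jP'_j\ne\emptyset$, and Lemma 3.2 applies.

In type II, base change shows that $i^!\mathcal K_j$ is a $*$-extension from $P_j^-\cap\Omega_j$. By (3.5) this set is nonempty. Hence

$$P'_{j-1}n_{j-1}^{-1}P_j^-\cap P'_jn_j^{-1}P_j^-\ne\emptyset .$$

Apply Lemma 3.2 to the ordered pair of data $(L',a')$, $(L,-a)$. Its function takes the value $\operatorname{Im}\langle n\cdot a',-a\rangle=\omega(n)$ at $n^{-1}$. This proves the claim.

By (3.1), $\omega(x_r)=\omega(x_0)$. So $A=0$ unless $x_0=x_1=\dots=x_r$. All other sequences contribute zero to (3.2).

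Now let $\mathbf x$ be constant. Then $x_0$ is $F$-stable, and by Lang's theorem it contains an element $g\in G^F$. Replace $(L',a',M')$ by its conjugate under $g$. We may then assume that $x_0=LL'$, and that $K=L\cap L'$ contains an $F$-stable maximal torus $T$ of $G$.

### 3.6. The case $K\ne L$ contributes zero

The pair $(K,a')$ is a $\zeta$-datum of $L$. Its chain is $Q_j=L\cap P'_j=KV_j$, where $V_j=L\cap U'_j$. Multiplying on the left by elements of $N_L(T)$, we may take all $n_j$ in $L'$. Then $\Omega_j\subset P'_{j-1}P'_j$. We prove (3.4) from three properties of $A$.

(a) *$A_j$ is a $*$-extension from $Q_{j-1}Q_j$.* In type I, (F3) gives $\rho_j(P_{j-1}P_j\cap P'_j)\subset Q_j$. So $A_j$ is supported on the closed subgroup $Q_j=Q_{j-1}$. In type II, (F3) gives $\rho^-(P_j^-\cap P'_{j-1}P'_j)\subset Q_{j-1}Q_j$, and we use (3.5).

(b) *$A_j$ is equivariant for $V_{j-1}$ on the left and $V_j$ on the right.* This holds because $\mathcal K_j$ is equivariant for $U'_{j-1}\times U'_j$.

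(c) *$A$ is equivariant for the gauge action of $\prod(H_j\cap L)$, a product of Borel subgroups of $L$.* Indeed, $\boxtimes\mathcal K_j$ is gauge equivariant for $\prod H_j$ by construction, and $\prod\rho_j$ commutes with the gauge action of $L^r$.

Let $\mathbb D$ denote Verdier duality. By (a), $\mathbb DA$ is an extension by zero from $\prod Q_{j-1}Q_j$. By (b), its cohomology sheaves are constant on the fibres of $\prod Q_{j-1}Q_j\to K^r$.

The gauge action of $K^r$ permutes these fibres transitively and preserves $m^*\mathcal L_{M^\vee}$. The fibre over $1$ is $\prod V_{j-1}V_j$. Its preimage under the map $\Lambda$ of $L$ is a $\prod V_j$-torsor over $Y^L_{a'}$, and $\Lambda^*m^*\mathcal L_{M^\vee}$ is the constant complex $M^\vee$. So on every fibre, the compactly supported cohomology of $m^*\mathcal L_{M^\vee}$ is a shift of

$$\big(R\Gamma_c(Y^L_{a'},k)\otimes M^\vee\big)_{hL^F}=({}^*\!R^{L}_{a'}M)^\vee .$$

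This is zero because $M$ is cuspidal. Therefore

$$R\Gamma_c(L^r,\ m^*\mathcal L_{M^\vee}\otimes\mathbb DA)=0.\tag{3.6}$$

By (c), $\Lambda^*A$ descends to an $L^F$-equivariant complex $\mathcal E$ on the projective variety $\mathcal B=\prod L/(H_j\cap L)$. The complex $V=M\otimes R\Gamma(\mathcal B,\mathcal E)$ is perfect over $kL^F$, because $M$ is. By Lemma 3.1, (3.6) says that $(V^\vee)_{hL^F}=0$. Hence $V_{hL^F}=V^{hL^F}=0$. A second application of Lemma 3.1 gives (3.4).

### 3.7. The case $K=L$

Now $L=L'$, since the dimensions agree. We compute $\mathcal T_{\mathbf x}(E)$ directly. Put $I_j=U_j\cap U'_j$, so that $P_j\cap P'_j=LI_j$ and $\mathcal O_{\mathbf x}=\prod G/LI_j$. We claim that

$$P_{j-1}P_j\cap\overline{P'_{j-1}P'_j}=P_{j-1}P_j\cap P'_{j-1}P'_j=I_{j-1}LI_j .$$

The second equality is (F3). The first is clear in type I. In type II, conjugation by $\lambda$ contracts each element of $P_j$ to a point of $L$. The set $P'_{j-1}P'_j$ contains $L$, is stable under this action, and is open in its closure. This proves the claim.

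So the restriction of $\iota_!\underline M\boxtimes\iota_*\underline E$ to $\mathcal O_{\mathbf x}$ is the extension by zero of $\underline M\boxtimes\underline E$ from $\{(g_jLI_j):h_j\in I_{j-1}LI_j\}$. Over this variety, both $Y(\mathbf P)$ and $Y(\mathbf P')$ pull back to the $L^F$-torsor

$$\tilde Y=\{(g_jI_j):h_j\in I_{j-1}I_j\}.$$

Thus $\mathcal T_{\mathbf x}(E)=R\Gamma_c(\tilde Y,k)_{hG^F}\otimes^{\mathbf L}_{kL^F}(M\otimes E)$.

The preimage of $\tilde Y$ in $G^r$ is a $\prod I_j$-torsor over $\tilde Y$. It is also a $G^F$-torsor over the affine space $\prod I_{j-1}I_j$. Hence $R\Gamma_c(\tilde Y,k)_{hG^F}=k[-2\delta]$, with trivial action of $L^F$, where

$$\delta=\sum_{j=1}^r(\dim I_{j-1}I_j-\dim I_j).$$

The number $\delta$ counts how often a root leaves $I_j$ along the chain. Since $\dim I_r=\dim I_0$, it also counts how often a root enters. Whenever a pair $\pm\alpha$ changes sign for one datum, exactly one of $\pm\alpha$ is positive for the other datum, and that root enters or leaves. There are $\nu$ such changes for each datum, so $2\delta=2\nu$.

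Consequently

$$\mathcal T_{\mathbf x}(M'^\vee)[2\nu]=(M\otimes M'^\vee)_{hL^F}=R\mathrm{Hom}_{kL^F}(M',M).$$

Undoing the conjugation by $g$, these terms are indexed by the cosets $L^Fg$ with ${}^gL'=L$. With (3.2), this proves Theorem 2.1. ∎

## 4. Blocks of central defect are cuspidal

Call $\zeta$ **adapted** if $q\zeta-1$ lies in a prime ideal above $\ell$ of the ring of algebraic integers. If $q$ is an integer of order $d$ modulo $\ell$, every $\zeta$ of order $d$ is adapted, because $\ell\mid\Phi_d(q)$.

**Proposition 4.1.** *Let $\zeta$ be adapted, and let $e$ be a block of $kL^F$ with defect group $D\le Z^\circ(L)$. Then $kL^Fe$ is cuspidal.*

*Proof.* We have $D=Z^\circ(L)^F_\ell$, and $kL^Fe$ is a matrix algebra over $kD$. Let $\Pi$ be its indecomposable projective module. Suppose $M={}^*\!R_c\Pi\ne0$ for a $\zeta$-datum $(K,c)$ of $L$ with $K\ne L$, and choose $\dim K$ minimal. By (2.2), $M$ is cuspidal.

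*Step 1: the class of $M$ in the Grothendieck group is nonzero.* Put

$$E=R\mathrm{Hom}(\Pi,R_cM)\cong R\mathrm{Hom}(M,M),$$

a complex of $kD$-modules. Then $eR_cM\cong\Pi\otimes_{kD}E$. So $M\otimes^{\mathbf L}_{kD}E$ is a direct summand of ${}^*\!R_cR_cM$.

Let $t$ and $s$ be the top cohomological degrees of $M$ and $E$. As $kD$ is local, this summand has nonzero cohomology in degree $t+s$. Theorem 2.1, applied in $L$ with $M'=kK^F$, shows that ${}^*\!R_cR_cM$ has no cohomology above degree $t$. Hence $s\le0$.

Since $M$ is perfect over a symmetric algebra, $H^i(E)$ is dual to $H^{-i}(E)$. So $E$ is concentrated in degree zero. It is nonzero, so its Euler characteristic is nonzero. Therefore $[M]\ne0$.

*Step 2: the class of $M$ is zero.* This is a standard character argument; see [GM, Chapters 2 and 3] for the facts used. Let $\Psi$ be the ordinary character of the lift of $\Pi$. The Brauer character of $M$ is the restriction of ${}^*\!R_K^L\Psi$ to $\ell$-regular elements.

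The regular character is a combination of Deligne–Lusztig characters, so $\langle\Psi,R_T^L\theta\rangle\ne0$ for some $(T,\theta)$. As $\Psi$ vanishes on $\ell$-singular elements, we may replace $\theta$ by its $\ell'$-part. So $e$ contains an irreducible character $\chi$ in the Lusztig series of an $\ell'$-element. On $\ell$-regular elements, $\Psi$ is a multiple of $\chi$.

By the character formula, the value of a Lusztig restriction at $y$ depends linearly on the values at elements with the same semisimple part as $y$. It therefore suffices to show that ${}^*\!R^L_K\chi(y)=0$ for $\ell$-regular $y\in K^F$.

The vector $c$ gives the eigenvalue $q\zeta$ of $F$ on the cocharacters of $Z^\circ K/Z^\circ L$. So $\ell$ divides $|\det(F-1)|=|(Z^\circ K/Z^\circ L)^F|$. Hence there is an $\ell$-element $z\in Z^\circ(K)^F\setminus D$.

All constituents of ${}^*\!R_K^L\chi$ lie in Lusztig series of $\ell'$-elements, so they have $z$ in their kernel. Thus ${}^*\!R^L_K\chi(y)={}^*\!R^L_K\chi(zy)$. The right side is zero, because $\chi$ vanishes on elements whose $\ell$-part lies outside $D$.

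The two steps contradict each other. ∎

## 5. A criterion for splendid equivalence

Let $b$ be a block of a finite group $\Gamma$ with maximal Brauer pair $(D,e)$, where $D$ is abelian. Put $H=C_\Gamma(D)$ and $N=N_\Gamma(D,e)$. Then $N/H$ is an $\ell'$-group, and $kHe$ is a matrix algebra over $kD$.

We regard bimodules as modules for direct products, and write $X(R)$ for the Brauer construction at an $\ell$-subgroup $R$. Call a bounded complex $C$ of $\ell$-permutation $(k\Gamma,kHe)$-bimodules **admissible** if the indecomposable summands of its terms have vertices in $\Delta D$, and $C(\Delta D)\simeq kHe$. We write ${}^gC$ for the complex obtained by transport of structure along $g$.

Let $X,X'$ be $\ell$-permutation $(k\Gamma,kHe)$-bimodules with vertices in $\Delta D$. Let $R\le D\times D$ have projections $p_1,p_2$. For a homomorphism $\rho:R\to\Gamma$, put $R^i_\rho=\{(\rho(u),p_i(u)):u\in R\}$. The Brauer functor gives a natural isomorphism

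$$\mathrm{Hom}_{k\Gamma}(X,X')(R)\cong\bigoplus_{\rho}\mathrm{Hom}_{kC_\Gamma(\rho R)}\big(X(R^1_\rho),X'(R^2_\rho)\big),\tag{5.1}$$

where $\rho$ runs over $\Gamma$-conjugacy classes of homomorphisms.

To check this well-known formula, we may take $X=k\Omega$ and $X'=k\Omega'$ with $\Gamma$ acting freely on $\Omega$ and $\Omega'$. The left side has as basis the $R$-stable $\Gamma$-orbits on $\Omega\times\Omega'$. Each such orbit has points fixed by the $\rho$-twisted action of $R$ for exactly one class of $\rho$. These points form a single $C_\Gamma(\rho R)$-orbit, which gives a basis element of the right side.

For $x\in N$, put $R_x=\{(xux^{-1},u):u\in D\}$. This is a central subgroup of $H\times H$, and it is the vertex of the indecomposable bimodule $x\,kHe$. For $R=R_x$, only one class of $\rho$ can contribute to (5.1).

**Proposition 5.1.** *Let $C,C'$ be admissible. Assume that:*

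1. *for all $g\in\Gamma$ and $Q\le D\cap{}^gD$, the complex $\mathrm{Hom}^\bullet_{kC_\Gamma(Q)}\big(C(\Delta Q),({}^gC')(\Delta Q)\big)$ has cohomology only in degree $0$;*
2. *$\dim H^0\mathrm{Hom}^\bullet_{k\Gamma}(C,C')=\dim kNe$.*

*Then $\mathrm{Hom}^\bullet_{k\Gamma}(C,C')\simeq kNe$ as complexes of $kH$-bimodules.*

*Proof.* Put $E^\bullet=\mathrm{Hom}^\bullet_{k\Gamma}(C,C')$. Its terms are $\ell$-permutation modules with vertices in $D\times D$. A summand in (5.1) vanishes unless $\rho$ is $\Gamma$-conjugate to both $p_1$ and $p_2$. The remaining summands are complexes of the form in (1). So every $E^\bullet(R)$ has cohomology only in degree $0$.

It follows that $E^\bullet\simeq E:=H^0(E^\bullet)$, and that $E$ is an $\ell$-permutation module [Bo]. We recall the argument. A map of $\ell$-permutation modules that is onto on all Brauer quotients is onto on the fixed points of every $\ell$-subgroup, by induction on its order. Such a map splits. This removes the terms of positive degree, and duality removes those of negative degree.

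By (5.1) and admissibility, $E(R_x)\cong x\,kHe$. Since $R_x$ is central, $E(R_x)$ is isomorphic to a direct summand of $E$. The bimodules $x\,kHe$, for $x\in N/H$, are indecomposable and pairwise non-isomorphic. So their sum $kNe$ is a direct summand of $E$. By (2), it is all of $E$. ∎

**Proposition 5.2.** *Let $\Gamma$ be normal of $\ell'$-index in $\tilde\Gamma$, and put $\tilde N=N_{\tilde\Gamma}(D,e)$. Let $C$ be admissible. Suppose that $\mathrm{Hom}^\bullet_{k\Gamma}(C,{}^nC)\simeq kNe$ as complexes of $kH$-bimodules, for all $n\in\tilde N$.*

*Then, after removing a contractible summand, $C$ extends to $(\Gamma\times N)\Delta\tilde N$. The extension is a splendid Rickard complex between $k\Gamma b$ and $kNe$. Moreover $H^0(C(\Delta D))\cong kHe$, with $\Delta\tilde N$ acting by conjugation.*

*Proof. Step 1: indecomposability.* Suppose $C=C_1\oplus C_2$. Since $kHe$ is indecomposable, we may assume $C_2(\Delta D)\simeq0$. The complex $\mathrm{End}^\bullet_{k\Gamma}(C_2)$ is homotopy equivalent to a direct summand of $kNe$. By (5.1), this summand has zero Brauer quotient at every $R_x$, so it is zero. Taking $\Delta H$-fixed points shows that $C_2\simeq0$.

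We may thus assume that $C$ is indecomposable. Its ring of chain endomorphisms $\mathrm{End}(C)$ is then local.

*Step 2: invariance.* Let $C',C''$ be $\tilde N$-conjugates of $C$. In homotopy categories of bimodules, consider the map

$$\mathrm{Hom}(C',C'')\to\mathrm{Hom}(C'(\Delta D),C''(\Delta D)).$$

By the hypothesis and (5.1), it is identified with the projection $(kNe)^{\Delta H}\to(kHe)^{\Delta H}$, so it is onto. Lift mutually inverse homotopy equivalences to maps $C\to{}^nC\to C$. The composite is not nilpotent, so it is invertible. Hence $C\cong{}^nC$.

*Step 3: extension.* Let $\Sigma$ be the group of pairs $(n,f)$, where $n\in\tilde N$ and $f$ is a $k$-linear automorphism of the complex $C$ with $f(\gamma vh)={}^n\gamma\,f(v)\,{}^nh$ for $\gamma\in\Gamma$ and $h\in H$. By Step 2, $\Sigma$ is an extension of $\tilde N$ by $\mathrm{End}(C)^\times$. The diagonal action embeds $H$ as a normal subgroup of $\Sigma$.

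An element $(n,f)$ acts on $H^0(C(\Delta D))=kHe$ by $y\mapsto z\cdot{}^ny$, for some $z\in Z(kHe)^\times$. Reducing $z$ modulo the radical gives a homomorphism $\Sigma\to k^\times$. It is trivial on $H$ and is the identity on scalars. Let $\Sigma_0$ be its kernel.

Then $\Sigma_0/H$ is an extension of the $\ell'$-group $\tilde N/H$ by the finite $\ell$-group $1+J(\mathrm{End}(C))$. It splits by the Schur–Zassenhaus theorem. A splitting extends $C$ to $(\Gamma\times H)\Delta\tilde N=(\Gamma\times N)\Delta\tilde N$.

The elements $z$ now form a 1-cocycle of $\tilde N/H$ with values in an $\ell$-group. It is a coboundary, which gives the assertion on $H^0(C(\Delta D))$. The extended terms are $\ell$-permutation modules with vertices in $\Delta D$, because the index is prime to $\ell$.

*Step 4: equivalence.* The right action gives a map $u:kNe\to\mathrm{End}^\bullet_{k\Gamma}(C)$ of complexes of $kN$-bimodules. By (5.1), it is a homotopy equivalence after the Brauer construction at $\Delta D$. The same then holds at every conjugate $R_x$.

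On restriction to $H\times H$, we may view $u$ as an endomorphism of $kNe$. Each indecomposable summand of $kNe$ has nonzero Brauer quotient at some $R_x$. By Fitting's lemma, this endomorphism is invertible. So the cone of $u$ is contractible over $H\times H$, and hence over $N\times N$.

The indecomposable complex $C$ lies in a single block of $\Gamma$. This block is $b$, since $C(\Delta D)\simeq kHe$. In the homotopy category of bimodules, consider the triangle

$$C\otimes_{kN}C^\vee\to k\Gamma b\to Z\to .$$

As $u$ is a homotopy equivalence, $C^\vee\otimes_{k\Gamma}Z\simeq0$. Tensoring with $C$ and with $C^\vee$ are biadjoint functors, so $\mathrm{Hom}(Z,C\otimes_{kN}C^\vee[1])=0$. The triangle therefore splits. Since $k\Gamma b$ is indecomposable, $Z\simeq0$. Thus $C$ is a Rickard complex. ∎

## 6. Proofs of Theorems A and B

By [Ri94, Ro02], $R\Gamma_c(Y_a,k)$ has a representative $\tilde R\Gamma_c(Y_a,k)$ that is a bounded complex of $\ell$-permutation bimodules. It is well defined up to homotopy. Its Brauer construction at an $\ell$-subgroup is the corresponding complex of the fixed point variety.

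By [BDR, §3], the summands of its terms may be taken to have vertices in $\Delta L^F$. Moreover, for an $\ell$-subgroup $Q\le Z(L)^F$,

$$Y_a^{\Delta Q}\cong C_{G^F}(Q)\times^{C_G^\circ(Q)^F}Y_a^{C_G^\circ(Q)}.\tag{6.1}$$

Here $(L,a)$ is regarded as a $\zeta$-datum of $C_G^\circ(Q)$.

**Theorem 6.1.** *Let $\zeta$ be adapted and let $(L,a)$ be a $\zeta$-datum of $G$. Let $b$ be a block of $kG^F$ with maximal Brauer pair $(D,e)$, and assume*

$$L=C_G^\circ(D),\qquad D\le Z^\circ(L),\qquad C_{G^F}(D)=L^F.\tag{6.2}$$

*Put $N=N_{G^F}(D,e)$ and $C=\tilde R\Gamma_c(Y_a,k)e$. Then $C$ is admissible. For every bijective endomorphism $\sigma$ of $G$ that commutes with $F$ and stabilises $(D,e)$,*

$$\mathrm{Hom}^\bullet_{kG^F}(C,{}^\sigma C)\simeq kNe$$

*as complexes of $kL^F$-bimodules. Up to homotopy, $C$ extends to a splendid Rickard complex between $kG^Fb$ and $kNe$.*

*Proof.* The block $e$ has central defect group $D$, so the vertices of the terms of $C$ lie in $\Delta D$. By (6.1), $Y_a^{\Delta D}=L^F$. Hence $C$ is admissible.

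The pair $(L,\sigma a)$ is a $\zeta$-datum, and $\sigma$ induces a universal homeomorphism $Y_a\to Y_{\sigma a}$. So ${}^\sigma C$ is the complex attached to $(L,\sigma a)$ and $e$. We check the two conditions of Proposition 5.1.

For (1), apply (6.1) and the ordinary Mackey decomposition for the normal subgroup $C_G^\circ(Q)^F$ of $C_{G^F}(Q)$. The complex in question becomes a direct sum of complexes

$$R\mathrm{Hom}_{kC_G^\circ(Q)^F}\big(R_a(kL^Fe),\ R_{a'}(kL'^Fe')\big).$$

Here $(L',a')$ is a $\zeta$-datum of $C_G^\circ(Q)$, and $(L',e')$ is $G^F$-conjugate to $(L,e)$. By Proposition 4.1, the projective module $kL'^Fe'$ is cuspidal. Theorem 2.1, applied in $C^\circ_G(Q)$, shows that each summand is concentrated in degree $0$.

For (2), note that $N_{G^F}(L)=N_{G^F}(D)$, because $D=Z^\circ(L)^F_\ell$. Theorem 2.1 gives the dimension

$$\sum_{g\in N_{G^F}(L)/L^F}\dim\mathrm{Hom}\big({}^g(kL^Fe),kL^Fe\big)=|N:L^F|\dim kL^Fe=\dim kNe .$$

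Proposition 5.1 now gives the homotopy equivalence. Proposition 5.2, with $\tilde\Gamma=\Gamma=G^F$, gives the last assertion. ∎

Theorem A is the case where $F$ is a Frobenius map and $\zeta$ has order $d$.

**Proof of Theorem B.** We verify the hypotheses of Theorem 6.1. We may assume $D\neq1$.

Suppose first that $F$ is a Frobenius map and that $\ell$ is as in (2). For an $\ell$-subgroup $D$ of $G^F$ contained in a torus, [CE04, §13.2] gives the following facts: $L=C_G^\circ(D)$ is a Levi subgroup, $C_{G^F}(D)=L^F$, and $Z(L)^F_\ell\le Z^\circ(L)$.

*Part (2).* By [CE94] (see also [CE04, Chapter 22]), a unipotent block $b$ is attached to a unipotent $d$-cuspidal pair $(L,\lambda)$. Put $Z=Z(L)^F_\ell$, and let $e$ be the block of $\lambda$. Then $L=C_G^\circ(Z)$, the pair $(Z,e)$ is a $b$-Brauer pair, and $e$ has defect group $Z$. If $b$ has abelian defect groups, this pair is therefore maximal. So (6.2) holds with $L$ $d$-split.

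*Part (1), for a Frobenius map.* Since the Sylow $\ell$-subgroups are abelian, $\Phi_d$ is the only cyclotomic factor of the order polynomial whose value at $q$ is divisible by $\ell$. Also $\ell$ satisfies the conditions in (2), and a Sylow $\ell$-subgroup lies in a $\Phi_d$-torus. See [Mal, §2] for these facts.

So (6.2) holds for every defect group $D$, with $L=C_G^\circ(D)$. Moreover $D$ lies in the $\Phi_d$-part $S$ of $Z^\circ(L)$. Then $L\subset C_G(S)\subset C_G^\circ(D)=L$, so $L$ is $d$-split.

*Part (1), for Suzuki and Ree groups.* Here $\ell\ge5$ is good, is not a torsion prime, and does not divide the order of the Weyl group. So $D$ lies in a maximal torus, $L=C_G(D)$ is a Levi subgroup, and (6.2) holds. Also $\varphi$ has order prime to $\ell$.

Let $X_1$ be the summand of $X_*(Z^\circ L)\otimes\mathbb Z_\ell$ on which $F-1$ is topologically nilpotent. Then $D\subset X_1\otimes\mu_{\ell^\infty}$. Fix an embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_\ell$. The eigenvalues of $F$ on $X_1$ have the form $q\zeta$, where $\zeta$ is an $\ell'$-root of unity and $q\zeta\equiv1$ modulo the maximal ideal. There is only one such $\zeta$, and it is adapted.

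A root vanishing on the $\zeta$-eigenspace vanishes on $X_1$, hence is trivial on $D$, and so is a root of $L$. A generic eigenvector therefore gives a $\zeta$-datum $(L,a)$, after complex conjugation if necessary. ∎

## 7. Proof of Theorem C

Let $S$ be a non-abelian simple group with a nontrivial abelian Sylow $\ell$-subgroup $D$. Say that $S$ has **property (I)** if the following holds whenever $S\le A\le\mathrm{Aut}(S)$ and $A/S$ is an $\ell'$-group:

> There is a splendid Rickard complex between the principal blocks of $kS$ and $kN_S(D)$ whose homotopy type is invariant under $N_A(D)$.

**Lemma 7.1.** *If $\ell\ge5$ and $S$ is not in the list of Theorem C, then $S$ has property (I).*

*Proof.* We use the classification of finite simple groups.

*Lie type in characteristic $p\ne\ell$, other than the Tits group.* Write $S=G^F/Z$ with $G$ simple and simply connected and $Z=Z(G)^F$. If $\ell$ divided $|Z|$, then $S$ would be $\mathrm{PSL}_n^\epsilon(q)$ with $\ell\mid(n,q-\epsilon)$. Its Sylow $\ell$-subgroups would then be non-abelian. So $Z$ is an $\ell'$-group.

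By the proof of Theorem B(1), Theorem 6.1 applies to the principal block of $G^F$. The group $Z$ acts trivially on both sides of $C$, so $C$ is an admissible complex for $S$. Every automorphism of $S$ is induced by a bijective endomorphism of $G$ commuting with $F$ [GLS, §2.5]. Theorem 6.1 thus gives the hypothesis of Proposition 5.2 for $S\trianglelefteq A$, and (I) follows.

*Lie type in characteristic $\ell$.* Here $S=\mathrm{PSL}_2(\ell^n)$. Okuyama's equivalence [Ok] is given by a splendid Rickard complex that extends to $(S\times N_S(D))\Delta N_A(D)$; see [CrR, §6.3]. This implies (I).

*Alternating groups $\mathfrak A_n$ with $n\ne6$.* Marcus [Ma04], using [ChR], constructs a splendid Rickard complex that extends to $(S\times N_S(D))\Delta N_{\mathfrak S_n}(D)$. This implies (I).

*The remaining groups.* These are $\mathfrak A_6$, the Tits group and the sporadic groups. Outside the list, $|D|=\ell$ in each case. Rouquier [Ro98] gives a two-term splendid Rickard complex $C=(P\to X)$. Here $P$ is projective, and $X$ is the unique non-projective indecomposable summand of the principal block restricted to $S\times N_S(D)$.

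The bimodule $X$ is invariant. So is $P$: in both principal blocks, every indecomposable projective module is the projective cover of some $\Omega^ik$, and hence is fixed by automorphisms.

Since $C$ is a Rickard complex, $\mathrm{Hom}(C,C[1])=0$ in the homotopy category of bimodules. So its differential has an open orbit in the affine space $\mathrm{Hom}(P,X)$ under $\mathrm{Aut}(P)\times\mathrm{Aut}(X)$. The same holds for each conjugate of $C$. Two open orbits meet, so $C$ is invariant. ∎

**Proof of Theorem C.** Let $\tilde\Gamma$ be a group as in the theorem, with abelian Sylow $\ell$-subgroup $D$. Factoring out $O_{\ell'}(\tilde\Gamma)$ changes neither principal block, so assume that this subgroup is trivial. By [FH, §5],

$$\Gamma:=O^{\ell'}(\tilde\Gamma)=D_0\times S_1\times\dots\times S_m,$$

where $D_0$ is an abelian $\ell$-group and the $S_i$ are non-abelian simple. Use the notation of §5 with $b$ and $e$ principal. Then $\tilde N=N_{\tilde\Gamma}(D)$ and $\tilde\Gamma=\Gamma\tilde N$.

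Choose one factor $S$ in each $\tilde N$-orbit on $\{S_i\}$. Apply Lemma 7.1 with $A$ the image of $N_{\tilde\Gamma}(S)$ in $\mathrm{Aut}(S)$, and transport the complex to the other factors of the orbit by $\tilde N$. Let $C$ be the outer tensor product of all these complexes with $kD_0$. It is a splendid Rickard complex between $k\Gamma b$ and $kNe$, and its homotopy type is $\tilde N$-invariant.

The terms of $C(\Delta D)$ are sums of copies of the bimodule $kHe\cong kD$. By (5.1), $\mathrm{End}^\bullet_{kH}(C(\Delta D))\simeq kHe$. Since $kD$ is local, $C(\Delta D)$ is homotopy equivalent to a shift of $kHe$. After shifting, the restriction of $C$ to $\Gamma\times H$ satisfies the hypotheses of Proposition 5.2. Replace $C$ by the extension to $(\Gamma\times N)\Delta\tilde N$ given there.

Marcus's theorem ([Ma96]; see also [CrR, §4]) says that an extension of a splendid Rickard complex to this diagonal subgroup induces to a splendid Rickard complex for the overgroups of $\ell'$-index. So

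$$\tilde C=\mathrm{Ind}_{(\Gamma\times N)\Delta\tilde N}^{\tilde\Gamma\times\tilde N}C$$

is a splendid Rickard complex between $k\tilde\Gamma b$ and $k\tilde Ne$.

It remains to see that $\tilde C$ matches the principal blocks. Put $\tilde H=C_{\tilde\Gamma}(D)$. Write $\tilde C=\bigoplus_{x\in\tilde N/N}xC$. By the condition on vertices, only cosets meeting $\tilde H$ contribute to the Brauer construction at $\Delta D$. The last assertion of Proposition 5.2 then gives $H^0(\tilde C(\Delta D))\cong k\tilde He$ as a $k\tilde H$-bimodule.

Suppose blocks $\tilde b$ of $\tilde\Gamma$ and $\tilde c$ of $\tilde N$ correspond, so that $\tilde b\tilde C=\tilde C\tilde c$. Applying the Brauer construction gives $\mathrm{Br}_D(\tilde b)=\tilde c$. By Brauer's third main theorem, the principal blocks correspond. ∎

The same proof shows that property (I) for the eleven listed pairs would give the splendid conjecture for all principal blocks with $\ell\ge5$.
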